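\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\mcl}{\mathcal}
\newcommand{\fm}{\mathfrak m}
\newcommand{\lo}{\underline{\ell}}
\newcommand{\up}{\overline{\ell}}
\newcommand{\sph}{\mu_{\mathrm{sph}}}
\newcommand{\perm}{{\boldsymbol{\pi}}}
\DeclareMathOperator{\LIS}{LIS}
\DeclareMathOperator{\LDS}{LDS}

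\title{The scaling limit of the longest increasing subsequence\\
for permutons constructed from SLE and LQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borga, Gwynne, and Sun proved that longest increasing subsequences are sublinear for a class of random permutons built from two space-filling SLE curves on a Liouville quantum gravity sphere. The class contains the meandric permuton and all of the skew Brownian permutons. We prove a scaling limit for the entire class: if $\sigma_n$ is the permutation induced by $n$ independent samples from the permuton, then $n^{-\alpha}\LIS(\sigma_n)$ converges in probability to a positive finite random variable, for a deterministic $\alpha\in(0,1)$. We show that $\alpha>1/2$ for the meandric permuton and for every skew Brownian permuton. We also obtain the sharp form of sublinearity for arbitrary permutations: among those within distance $\delta$ of the permuton, the largest possible value of $\LIS(\sigma)/|\sigma|$ is of order $\delta^{1-\alpha}$.
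\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \textbf{permuton} $\perm$ is a probability measure on the unit square with uniform marginals. The relative positions of $n$ independent points with law $\perm$ define a permutation $\sigma_n$, which is said to be \textbf{sampled from} $\perm$. We write $\LIS$ and $\LDS$ for the lengths of the longest increasing and decreasing subsequences. When $\perm$ is Lebesgue measure, $\sigma_n$ is uniform and it is classical that $\LIS(\sigma_n)/\sqrt n\to2$; see~\cite{Rom}.

The goal of this paper is to prove an analog of this limit theorem for the random permutons which Borga, Gwynne, and Sun~\cite{BGS} constructed from \textbf{Schramm-Loewner evolution (SLE)} and \textbf{Liouville quantum gravity (LQG)}. The proof does not use exact solvability. It rests on scale invariance and on the fact that the curves are locally determined by Gaussian free fields (GFFs).

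\subsection{Permutons constructed from SLEs and LQG}\label{sec-def}

Let $\gamma\in(0,2)$ and let $\sph$ be the area measure of a unit area $\gamma$-LQG sphere, embedded in $\CC$ with marked points $0,1,\infty$. Let $(\eta_1,\eta_2)$ be a pair of whole-plane space-filling SLE curves from $\infty$ to $\infty$, with parameters $\kappa_1,\kappa_2>4$, independent of $\sph$. We assume throughout that one of the following holds.
\begin{enumerate}[(I)]
\item The curves $\eta_1$ and $\eta_2$ are independent.
\item We have $\kappa_1=\kappa_2$, and the curves are the counterflow lines of a single whole-plane GFF with angles $0$ and $\vartheta-\pi/2$, where $\vartheta\in(-\pi/2,\pi/2)$; see~\cite[Section 2.4]{BGS}.
\end{enumerate}
No relation between $\gamma$ and the $\kappa_i$ is required. Let $\perm$ be the image of $\sph$ under the map whose $i$th coordinate at $z$ is the $\sph$-mass filled by $\eta_i$ before it reaches $z$.

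Case (I) with $\kappa_1=\kappa_2=8$ and $\gamma^2=(17-\sqrt{145})/3$ is the \textbf{meandric permuton}, conjectured in~\cite{BGS} to be the limit of uniform meanders. Case (II) with $\kappa_i=16/\gamma^2$ gives the \textbf{skew Brownian permutons} with parameters $(\rho,q)\in(-1,1)\times(0,1)$~\cite[Theorem 1.17]{Bor}.

The closest earlier results are the following.
\begin{itemize}
\item By~\cite[Theorem 1.13]{BGS}, for any random permutations of diverging size which converge in law to $\perm$, both $\LIS$ and $\LDS$ are sublinear in probability. We use this theorem as an input.
\item For permutations sampled from the Brownian separable permutons (the boundary case $\rho=1$, which is outside our class), power-law bounds were proved in~\cite{BDG}. The exact exponent and a scaling limit were obtained in~\cite{ABBDS}.
\item Directed distances in bipolar-oriented planar maps are exactly solvable, as first shown in~\cite{BG}. Borga, Gwynne, and Sol\'e-Pi~\cite{BGSP} prove tightness of longest directed path distances in such maps, and compute the $\LIS$ exponents of uniform Baxter, strong-Baxter, and related permutations. These maps correspond to a one-parameter subfamily of the skew Brownian permutons, with $\gamma<\sqrt2$ and exponent $2/(4-\gamma^2)$. Uniqueness of the subsequential limit is left open there.
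\end{itemize}
For general $(\rho,q)$ (see the survey~\cite[Section 7]{BFW}), and in case (I), we are not aware of any earlier upper bound better than $o(n)$.

\subsection{Main results}

\subsubsection{The longest increasing subsequence has a scaling limit}

From now on, $\sigma_n$ is sampled from $\perm$, conditionally on $\perm$.

\begin{thm}\label{thm-limit}
Let $\perm$ be any of the permutons of Section~\ref{sec-def}. There exist a deterministic $\alpha\in(0,1)$ and a random variable $\mcl X\in(0,\infty)$, determined by $\perm$, such that
\[
n^{-\alpha}\LIS(\sigma_n)\longrightarrow\mcl X\qquad\text{in probability.}
\]
The same holds for $\LDS(\sigma_n)$, with an exponent $\alpha'\in(0,1)$.
\end{thm}

\subsubsection{The exponent is larger than one half}

The Erd\H os-Szekeres theorem gives $\alpha+\alpha'\ge1$. We show that equality never holds.

\begin{thm}\label{thm-half}
We always have $\alpha+\alpha'>1$. In case (I), and in particular for the meandric permuton, $\alpha=\alpha'>1/2$. For every skew Brownian permuton with $(\rho,q)\in(-1,1)\times(0,1)$, we have $\alpha>1/2$ and $\alpha'>1/2$.
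\end{thm}

These two theorems establish the analogs, for sampled permutations, of the power law predicted in~\cite[Conjecture 1.18]{BGS} and of the lower bound asked for in~\cite[Problem 7.2]{BGS}. They do not give the value of $\alpha$, and they do not settle those questions for uniform meandric or pattern-avoiding permutations.

\subsubsection{The sharp rate of sublinearity}

Convergence to $\perm$ alone cannot imply more than sublinearity, since appending an increasing block of length $o(n)$ does not change the limit. Our last result gives the optimal bound in terms of the distance to $\perm$. For a permutation $\sigma$ of size $|\sigma|=n$, let $\perm_\sigma$ spread mass $1/n$ uniformly on each square $[\frac{j-1}n,\frac jn]\times[\frac{\sigma(j)-1}n,\frac{\sigma(j)}n]$. Let $d_\square(\perm,\perm')$ be the supremum of $|\perm(A)-\perm'(A)|$ over axis-parallel rectangles $A$. This distance metrizes weak convergence of permutons.

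\begin{thm}\label{thm-rate}
With $\alpha$ as in Theorem~\ref{thm-limit}, let
\[
\Phi(\delta):=\sup\big\{\LIS(\sigma)/|\sigma|\ :\ |\sigma|\ge1/\delta,\ d_\square(\perm_\sigma,\perm)\le\delta\big\}.
\]
Then $\Phi(\delta)/\delta^{1-\alpha}$ and its reciprocal are tight as $\delta\to0$.
\end{thm}

\subsection{Outline}

Increasing subsequences correspond to chains of points which the two curves visit in the same order. We cover a chain by dyadic squares of comparable LQG mass, as in~\cite{DS}. In Section~\ref{sec-prelim} we control sums of local random variables over these squares, for all chains at once, by a Peierls argument of the kind used for greedy lattice animals~\cite{CGGK}. In Section~\ref{sec-constants} this gives sub- and supermultiplicative inequalities with constant errors, and hence the order $n^\alpha$.

In Section~\ref{sec-conv} we compare the length of the longest chain with a continuum functional, and we show that if convergence failed then the best constant in the comparison could be improved. This strategy, and the use of bump functions to attract an optimal path, come from the proof of uniqueness of the LQG metric by Gwynne and Miller~\cite{GM}. Our double counting is in the spirit of Ding and Gwynne~\cite{DG}. Section~\ref{sec-half} proves Theorem~\ref{thm-half}.

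\section{Preliminaries}\label{sec-prelim}

Until Section~\ref{sec-sphere} we work in the whole plane. Let $h$ be a whole-plane GFF independent of the curves, with average zero on a fixed circle (the unit circle unless stated otherwise). Let $\mu$ be its $\gamma$-LQG measure~\cite{DS,BP}. Given $h$ and the curves, let $\Pi$ be a Poisson process on $\CC\times(0,\infty)$ with intensity $\mu\otimes dt$. We call the second coordinate the mark. For real $n>0$, let $\Pi_n\subset\CC$ consist of the points with mark at most $n$.

Unless stated otherwise, $c$ and $C$ are positive deterministic constants which may change from line to line. The letter $Y$ always denotes a nonnegative random variable with $\EE e^Y\le2$. We use the norm
\[
\|\xi\|:=\inf\{a>0:\EE e^{2|\xi|/a}\le2\}.
\]

\subsection{Chains and boxes}

Each $\eta_i$ is constructed from a whole-plane GFF viewed modulo a constant $2\pi\chi_i$~\cite{IG4}. Such a field is a GFF modulo additive constants together with an independent uniform phase in $\RR/2\pi\chi_i\mathbb Z$. Write $\wh h$ for the pair of fields in case (I), and for the common field in case (II). We use the following facts; see~\cite[Section 2.4]{BGS} for the first two.
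\begin{itemize}
\item When parametrized by Lebesgue measure, $\eta_i:\RR\to\CC$ is continuous, onto, and tends to $\infty$ at $\pm\infty$. The image of any nontrivial interval has nonempty interior. Each fixed point is a.s.\ hit once.
\item The joint law of $\wh h$ and the unparametrized curves is invariant under translations and dilations.
\item For a fixed open set $U$ and $\delta>0$, the restriction of $\wh h$ to the $\delta$-neighborhood of $U$ a.s.\ determines the collection of maximal segments of $\eta_i$ in $U$~\cite[Lemma 2.4]{GMS}.
\end{itemize}
The third fact says nothing about the order in which different segments are traversed.

Let $\Sigma$ be the set of points which each curve hits exactly once. It is a.s.\ dense and of full $\mu$-measure. For $z,w\in\Sigma$, write $z\prec w$ if both curves hit $z$ before $w$. For sets, $A\prec B$ means that $z\prec w$ for all $z\in A\cap\Sigma$ and $w\in B\cap\Sigma$.

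\begin{defn}
A \textbf{chain} is a finite subset of $\Sigma$ which is totally ordered by $\prec$. We write $L_n(A)$ for the largest size of a chain in $\Pi_n\cap A$.

A \textbf{box} is a set $R=\Sigma\cap\eta_1(I_1)\cap\eta_2(I_2)$, where $I_1,I_2$ are bounded open intervals. Its \textbf{corners} are the points of $\eta_1(\partial I_1)\cup\eta_2(\partial I_2)$. We say that $R$ contains a set $A\subset\CC$ if $A\cap\Sigma\subset R$. For an open disk $D$ and $z\in D\cap\Sigma$, let $R_D(z)$ be the box for which $I_i$ is the component of $\eta_i^{-1}(D)$ containing the hitting time of $z$.
\end{defn}

Boxes are order-convex: if $z\prec w\prec z'$ and $z,z'\in R$, then $w\in R$.

\begin{lem}\label{lem-box}
Almost surely, the following hold.
\begin{enumerate}[(i)]
\item A box contains a disk around each of its points.
\item Let $\Gamma$ be a chain, let $D_j$ be disjoint open disks, and let $z_j\in\Gamma\cap D_j$. The boxes $R_{D_j}(z_j)$ and the points of $\Gamma\setminus\bigcup_jD_j$ are together totally ordered by $\prec$. If $\Gamma$ lies in a box $R$ with no corner in $D_j$, then $R_{D_j}(z_j)\subset R$.
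\item For every $J$, every disk contains disks $B_1\prec\dots\prec B_J$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), the sets $\eta_i(\RR\setminus I_i)$ are closed and disjoint from the box. For (ii), the intervals defining the boxes $R_{D_j}(z_j)$ are disjoint and contain no hitting time of a point outside the disks. If $D_j$ contains no corner of $R$, then the $i$th interval of $R_{D_j}(z_j)$ meets $I_i$ but not $\partial I_i$, so it lies in $I_i$.

For (iii), the permutations $\sigma_n$ converge to $\perm$, so $\LDS(\sigma_n)/n\to0$ in probability by~\cite[Theorem 1.13]{BGS}. A fixed disk contains a positive proportion of the samples from $\sph$, so it a.s.\ contains points $z\prec w$. By (i) and (ii), small disks around them satisfy $B\prec B'$. This holds for all rational disks, and we iterate.
\end{proof}

All of these facts remain true if $\eta_2$ is reversed. Hence the results of Sections~\ref{sec-prelim}--\ref{sec-conv} also apply to decreasing subsequences.

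\subsection{Squares, masses, and local random variables}

Fix an arbitrary half-open axis-parallel square $S_0$. A \textbf{square} will mean a square of the dyadic grid of the plane generated by $S_0$. We write $|S|$ for the side length of $S$, and $rS$ for the open \emph{disk} of radius $r|S|$ with the same center. Note that $S'\subset S$ implies $rS'\subset rS$ for $r\ge1$. An \textbf{$S$-box} is a box $R_{2S}(z)$ with $z\in S\cap\Sigma$. By continuity of the curves, the number $K_S$ of $S$-boxes is finite.

For $s\in(1,4/\gamma^2)$, the $s$th moment of the $\mu$-mass of a disk of radius $r$ is $O(r^{\zeta(s)})$, locally uniformly in the center, where $\zeta(s)=(2+\gamma^2/2)s-\gamma^2s^2/2>2$; see~\cite{BP}. Fix such an exponent $s_0$, and fix $b>0$ with $bs_0<\zeta(s_0)-2$. For a disk $D$ of radius $r$, set
\[
\fm(D):=\sup\{(r/r')^b\mu(D'):D'\subset D\text{ a disk of radius }r'\},\qquad m(S):=\fm(20S).
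\]
Summing the moment bound over dyadic squares gives $\EE\,\fm(D)^{s_0}<\infty$. Clearly $\mu(D)\le\fm(D)$, and
\begin{equation}\label{eqn-decay}
\fm(D')\le(r'/r)^b\,\fm(D)\qquad\text{if $D'\subset D$ has radius $r'$.}
\end{equation}

\begin{defn}
A random variable is \textbf{local} to $S$ if it is determined by the restrictions of $h,\wh h,\Pi$ to $20S$, and is unchanged when a constant $x$ is added to $h$ and the marks are multiplied by $e^{-\gamma x}$. A family $(\xi_S)$ is local if each $\xi_S$ is local to $S$. A collection of squares is \textbf{separated} if the disks $40S$ are disjoint.
\end{defn}

The $S$-boxes, and the order $\prec$ within each of them, are local to $S$. A local variable defined by the same scale-invariant rule for all $S$ has a law which does not depend on $S$.

\subsection{Decoupling}

\begin{lem}\label{lem-dec}
There is a constant $C$ with the following property. If $S_1,\dots,S_k$ are separated, and the variables $F_j\ge0$ and events $E_j$ are local to $S_j$, then
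\[
\EE\prod_jF_j\le\prod_jC\,(\EE F_j^2)^{1/2},\qquad
\PP\Big[\bigcap_jE_j^c\Big]\le\prod_j\big(1-\PP[E_j]/C\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $D_j=20S_j$. We use the following case of~\cite[Theorem 1(i)]{CDP}. If the covariance matrix of jointly Gaussian centered vectors $V_1,\dots,V_k$ is at most twice its block diagonal part, then for nonnegative functions $G_j$ of $V_j$,
\begin{equation}\label{eqn-holder}
\EE\prod_jG_j\le\prod_j(\EE G_j^2)^{1/2}.
\end{equation}
Let $\varphi_j$ be mean-zero test functions supported in $D_j$, and let $u$ have finite Dirichlet energy. Extending $u|_{D_j}$ to the plane by inversion doubles its energy, so
$|(\varphi_j,u)|\le\sqrt2\,\|\varphi_j\|_{\dot H^{-1}}\|\nabla u\|_{L^2(D_j)}$.
By Cauchy-Schwarz and duality, $\|\sum\varphi_j\|_{\dot H^{-1}}^2\le2\sum\|\varphi_j\|_{\dot H^{-1}}^2$. This is the required covariance bound for the restrictions of a GFF to the $D_j$, each taken modulo constants. By martingale approximation, \eqref{eqn-holder} holds whenever $G_j$ is a function of $(h,\wh h)|_{D_j}$ with every field taken modulo constants.

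It remains to treat the phases and $\Pi$. Let $\psi_j$ be scaled translates of one smooth function, equal to $1$ on $D_j$ and $0$ outside $40S_j$. They are orthogonal in the Dirichlet space and have the same energy. So each field in $\wh h$ can be written as $h^\perp+\sum_jZ_j\psi_j$, where the $Z_j$ are i.i.d.\ Gaussians of a fixed variance, independent of $h^\perp$. Given $h$ and the fields $h^\perp$, the $F_j$ are independent, and the phases on $D_j$ have a density between $1/C$ and $C$ with respect to the uniform law. The conditional mean of $F_j$ therefore lies between $G_j/C$ and $CG_j$, where $G_j$ is the conditional mean of $F_j$ given the fields on $D_j$ modulo constants.

Applying~\eqref{eqn-holder} to $G_j$ gives the first bound. Taking $F_j=\one_{E_j}$ and applying it to $1-G_j/C\in[0,1]$ gives the second.
\end{proof}

The next lemma converts events of positive probability into events of high probability.

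\begin{lem}\label{lem-abundance}
For $p,\delta\in(0,1)$ and $J\ge1$, there exist $k\ge1$ and $C$ such that the following holds. Let $(E_S)$ be local events of probability at least $p$. For each $S$, the following event is local to $S$ and has probability at least $1-\delta$: every $S$-box contains squares $S_1\prec\dots\prec S_J$ of side $2^{-k}|S|$ such that $E_{S_j}$ occurs and $m(S_j)\ge m(S)/C$ for each $j$.
\end{lem}

\begin{proof}
Locality holds since $20S_j\subset20S$. By Lemma~\ref{lem-box} and the finiteness of $K_S$, there is a deterministic finite list of disks such that, with probability at least $1-\delta/3$, each $S$-box contains $J$ ordered disks from the list. For large $k$, each disk of the list contains as many separated squares of side $2^{-k}|S|$ as we wish. By Lemma~\ref{lem-dec}, with probability at least $1-\delta/3$ each of these disks contains such a square whose event occurs. Finally, choose $C$ so that the finitely many relevant mass ratios are at most $C$ with probability at least $1-\delta/3$.
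\end{proof}

\subsection{Covering and packing along a chain}

For a finite collection $\mcl S$ of subsquares of $S_0$, let $[\mcl S]$ be the number of subsquares of $S_0$ which contain a member of $\mcl S$.

\begin{lem}\label{lem-peierls}
There is $C_0\ge1$ such that, for any local $\xi_S\ge0$ with $\|\xi_S\|\le1$, there is a variable $Y$ with $\sum_{S\in\mcl S}\xi_S\le C_0[\mcl S]+Y$ for all separated $\mcl S$ simultaneously.
\end{lem}

\begin{proof}
A collection with $[\mcl S]=k$ is described by a rooted tree with $k$ vertices, where at each vertex we record which children are present and whether the vertex is in $\mcl S$. So there are at most $32^k$ such collections. For each separated one, Lemma~\ref{lem-dec} gives $\EE\exp(\sum_{\mcl S}\xi_S)\le C^k$. Thus $Y=\sup_{\mcl S}(\sum_{\mcl S}\xi_S-C_0[\mcl S])_+$ satisfies $\EE e^Y\le1+\sum_{k\ge1}(32Ce^{-C_0})^k\le2$ for large $C_0$.
\end{proof}

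A subsquare $S$ of $S_0$ is \textbf{$\ep$-heavy} if $m(S)\ge\ep$. Ancestors of heavy squares are heavy, and by~\eqref{eqn-decay} there are finitely many heavy squares. For $\Gamma,A\subset S_0$, define
\[
T_\ep(\Gamma):=\#\{\text{$\ep$-heavy squares meeting $\Gamma$}\},\qquad
T^*_\ep(A):=\max\{T_\ep(\Gamma):\Gamma\subset A\text{ a chain}\}.
\]
For $\ep\le m(S_0)$, the maximal non-heavy squares partition $S_0$. We cut each of them into $16^2$ equal squares, called \textbf{$\ep$-cells}. Each cell has $m(S)<\ep$ and lies five generations below a heavy square. Consequently,
\begin{equation}\label{eqn-cells}
\big[\{\text{$\ep$-cells meeting $\Gamma$}\}\big]\le CT_\ep(\Gamma).
\end{equation}

\begin{lem}[Covering]\label{lem-cover}
If $\xi_S\ge0$ are local and $\|\xi_S\|\le a$, then there is a variable $Y$ such that for all $\ep\le m(S_0)$ and all $\Gamma\subset S_0$,
\[
\sum_{\text{$\ep$-cells $S$ meeting $\Gamma$}}\xi_S\le Ca\,(T_\ep(\Gamma)+Y).
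\]
\end{lem}

\begin{proof}
Let $S,S'$ be maximal non-heavy squares with $4S\cap4S'\ne\emptyset$. If $|S'|\le|S|/4$, the parent $P$ of $S'$ satisfies $20P\subset20S$. Since $P$ is heavy, so is $S$, a contradiction. Hence the side lengths differ by a factor of at most $2$. A cell $S''\subset S$ has $40S''\subset4S$. It follows that each disk $40S''$ meets boundedly many others, so the cells can be split into boundedly many separated collections. Apply Lemma~\ref{lem-peierls} and~\eqref{eqn-cells} to each collection.
\end{proof}

For $A\ge1$, call $S\subset S_0$ \textbf{$(\ep,A)$-tame} if $m(S)\ge\ep$ and $\fm(100S)\le A\ep$. Suppose that $S,S'$ are tame, $|S'|\le|S|$, and $40S\cap40S'\ne\emptyset$. Then $20S'\subset100S$, so $(|S|/|S'|)^b\le A$ by~\eqref{eqn-decay}. Therefore, for a constant $M_A$,
\begin{equation}\label{eqn-tame}
\text{the $(\ep,A)$-tame squares can be split into $M_A$ separated collections.}
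\end{equation}

\begin{lem}[Packing]\label{lem-pack}
For $A\ge1$ there are $p_A,c_A>0$ such that the following holds. If $(E_S)$ are local events of probability at least $1-p_A$, there is a variable $Y$ such that, for all $\ep>0$ and $\Gamma\subset S_0$, one can find at least
\[
c_A\big(T_\ep(\Gamma)-128\,T_{A\ep}(\Gamma)-42-Y\big)
\]
separated $(\ep,A)$-tame squares $S$ which meet $\Gamma$ and for which $E_S$ occurs.
\end{lem}

\begin{proof}
A heavy square which is not tame is either one of the $21$ squares of generation at most two, or has an $A\ep$-heavy ancestor three generations above it. So at least $T_\ep(\Gamma)-64T_{A\ep}(\Gamma)-21$ tame squares meet $\Gamma$. Split them as in~\eqref{eqn-tame}. Each resulting collection has $[\mcl S]\le T_\ep(\Gamma)$. For small $p_A$, Lemma~\ref{lem-peierls} applies to $\xi_S=2M_AC_0\one_{E_S^c}$. It shows that $E_S$ fails for at most $(T_\ep(\Gamma)+Y)/2$ of these squares in total. Keep the collection with the most remaining squares, and take $c_A=1/(2M_A)$.
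\end{proof}

None of the constants in these lemmas depends on $S_0$.

\section{The longest increasing subsequence up to constants}\label{sec-constants}

Being a chain is not a local property, so we introduce a substitute. A \textbf{weak chain} in $S$ is a finite subset of $S\cap\Sigma$ whose intersection with each $S$-box is a chain. Every chain in $S$ is a weak chain, and every weak chain is a union of $K_S$ chains. The intersection of a weak chain with a subsquare $S'$ is a weak chain in $S'$. For $v\ge1$, let
\[
\tau_S(v):=\max_{\Gamma\text{ weak chain in }S}\#\{S'\subset S:\ S'\cap\Gamma\ne\emptyset,\ m(S')\ge m(S)/v\}.
\]
For $v>0$, let $\lambda_S(v)$ be the largest size of a weak chain in $S$ contained in $\Pi_{v/m(S)}$. Both variables are local and nondecreasing in $v$. We omit the subscript when $S=S_0$. By~\eqref{eqn-decay}, we have $1\le\tau(v)\le Cv^{2/b}$. Define
\[
t(v):=\max\{x:\PP[\tau(v)\ge x]\ge1/2\},\qquad
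\alpha:=\limsup_{v\to\infty}\frac{\log t(v)}{\log v}<\infty .
\]

\begin{prop}\label{prop-tau}
We have $\alpha>0$, and a.s.\ $0<\inf_{v\ge1}v^{-\alpha}\tau(v)\le\sup_{v\ge1}v^{-\alpha}\tau(v)<\infty$. Moreover, $\sup_{v\ge1}\EE\exp(sv^{-\alpha}\tau(v))<\infty$ for every $s>0$.
\end{prop}

\begin{proof}
Fix a square $S_1$ with $3S_1\subset S_0$.

\medskip\noindent\textit{Step 1: growth.}
Suppose that $\PP[\tau(v)\ge x]\ge p$. Choose $K=K(p)$ with $\PP[K_S>K]\le p/2$. Let $E_S(v,x)$ be the event that some chain lying in a single $S$-box meets at least $x/K$ squares $S'\subset S$ with $m(S')\ge m(S)/v$. This event is local and has probability at least $p/2$.

Apply Lemma~\ref{lem-abundance} to $S_1$ with $J=2K$, and concatenate the $J$ resulting chains. Since $m(S_0)/m(S_1)$ is a.s.\ finite, we get, for each $\delta>0$, a constant $C=C(p,\delta)\ge2$ such that
\begin{equation}\label{eqn-growth}
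\PP[\tau(v)\ge x]\ge p\quad\Longrightarrow\quad\PP[\tau(Cv)\ge2x]\ge1-\delta .
\end{equation}
In particular $t(Cv)\ge2t(v)$, so $\alpha>0$.

\medskip\noindent\textit{Step 2: the almost sure upper bound.}
Suppose that $\sup_vv^{-\alpha}\tau(v)=\infty$ with probability $4p>0$. In this step, $T_\ep$ and $T_\ep^*$ are defined with $S_1$ in place of $S_0$. Put $\tau^*(u)=T^*_{m(S_1)/u}(S_1)$. This is at least $\tau_{S_1}(u)/K_{S_1}$ for $u\ge1$, and is zero for $u<1$. Fix a power of two $A$ with $A^\alpha\ge512$. Given a large $M$, choose $U$ so that
\[
\PP\Big[\max_{u\le U}u^{-\alpha}\tau^*(u)\ge M\Big]\ge3p,
\]
where $u$ ranges over $\{1,2,4,\dots\}$.

Let $V\ge U$. For each $u\le U$, apply Lemma~\ref{lem-abundance} with $J=1$ and $\delta=p_A$ to the events $E_S(V/u,t(V/u))$. Then apply Lemma~\ref{lem-pack} to the resulting events, obtaining a variable $Y_u$. If $M$ is large, then with probability at least $1-\sum_u2e^{-Mu^\alpha/4}\ge1-p$ we have $Y_u\le Mu^\alpha/4$ for all $u\le U$. With probability at least $1-p$ we also have $m(S_1)\ge m(S_0)/C$.

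Work on the intersection of these three events. Let $u\le U$ maximize $u^{-\alpha}\tau^*(u)$, let $\ep=m(S_1)/u$, and let $\Gamma$ be a chain attaining $\tau^*(u)$. Maximality gives $T_{A\ep}(\Gamma)\le A^{-\alpha}T_\ep(\Gamma)$. So Lemma~\ref{lem-pack} supplies at least $c_AMu^\alpha/4$ separated heavy squares $S$ meeting $\Gamma$. For each of them, an $S$-box meeting $\Gamma$ contains a chain which meets at least $c\,t(V/u)$ squares $S'\subset3S$ with
\[
m(S')\ge\ep u/(CV)\ge m(S_0)/(C^2V).
\]
By Lemma~\ref{lem-box}(ii), the union of these chains is a chain in $S_0$. This happens with probability at least $p$. Applying~\eqref{eqn-growth}, we find that $g(v)=v^{-\alpha}t(v)$ satisfies
\[
g(C'V)\ge c'M\min_{u\le U}g(V/u)\qquad\text{for all }V\ge U,
\]
where $c'$ and $C'\ge2$ do not depend on $M,U,V$. Take $M\ge2/c'$. Iteration shows that $g$ grows at least like a positive power, which contradicts the definition of $\alpha$.

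\medskip\noindent\textit{Step 3: exponential moments.}
Let $a(v)=\|\tau(v)\|\ge1$. Let $u,v\ge1$ and $\ep=m(S_0)/u$. An $(\ep/v)$-heavy square meeting a weak chain $\Gamma$ either contains, or is contained in, an $\ep$-cell meeting $\Gamma$. At most $\tau_S(v)$ such squares lie in the cell $S$. By~\eqref{eqn-cells} and Lemma~\ref{lem-cover},
\begin{equation}\label{eqn-sub}
\tau(uv)\le C_1a(v)\big(\tau(u)+Y_v\big),\qquad\text{and so}\qquad a(uv)\le Ca(u)a(v).
\end{equation}
Fix $u$ with $u^\alpha\ge8C_1$. All $\ep$-cells belong to a deterministic finite set of squares, which depends only on $u$. Let $F$ be the event that $\tau_S(v)>Mv^\alpha$ for some square in this set. By Step 2, $\PP[F]\to0$ as $M\to\infty$, uniformly in $v$. Since $\tau(u)$ is bounded,
\[
\EE\exp\big(\tfrac12(\tau(u)+Y_v)\one_F\big)\le1+C(u)\PP[F]^{1/2}\le2
\]
for a suitable $M$. Thus $\|(\tau(u)+Y_v)\one_F\|\le4$. On $F^c$ we have $\tau(uv)\le C(u)Mv^\alpha$. Hence
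\[
a(uv)\le4C_1a(v)+Cv^\alpha\le\tfrac12u^\alpha a(v)+Cv^\alpha .
\]
Iteration and monotonicity give $a(v)\le Cv^\alpha$. Returning to~\eqref{eqn-sub} with an arbitrary $u$, we get
\[
V^{-\alpha}\tau(V)\le C(u)+Cu^{-\alpha}Y_{V/u}\qquad\text{for }V\ge u .
\]
Taking $u$ large in terms of $s$ proves the bound on exponential moments.

\medskip\noindent\textit{Step 4: the almost sure lower bound.}
By~\eqref{eqn-sub}, $Ca(v)$ is nondecreasing and submultiplicative. If $Ca(v)<v^\alpha$ for one $v>1$, then $a(V)$, and hence $t(V)$, would be $O(V^\beta)$ for some $\beta<\alpha$. Therefore $a(v)\ge cv^\alpha$ for all $v$. In view of the exponential moments, $v^{-\alpha}\tau(v)$ cannot tend to zero in probability along any sequence. So $\PP[\tau(v)\ge cv^\alpha]\ge c$ for all $v$, and~\eqref{eqn-growth} gives
\begin{equation}\label{eqn-lower-tight}
\lim_{\delta\to0}\sup_{V\ge1}\PP[\tau(V)\le\delta V^\alpha]=0 .
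\end{equation}
By~\eqref{eqn-sub}, with $u$ ranging over powers of two,
\[
\PP\big[\exists u\in[u_0,V]:\tau(u)\le\delta u^\alpha\big]\le\PP[\tau(V)\le C\delta V^\alpha]+\sum_{u\ge u_0}2e^{-\delta u^\alpha}.
\]
Send $V\to\infty$, then $u_0\to\infty$, then $\delta\to0$. By~\eqref{eqn-lower-tight} and monotonicity, $\liminf_vv^{-\alpha}\tau(v)>0$ a.s.
\end{proof}

We now pass to Poisson points. For a finite non-atomic measure $\nu$ on $\Sigma$, let $\Lambda(\nu)$ be the mean size of the longest chain in a Poisson process of intensity $\nu$, with the curves held fixed. This functional is monotone and subadditive in $\nu$. It is additive for measures carried by sets $A\prec B$. Moreover,
\begin{equation}\label{eqn-var}
\text{the size of the longest chain has variance at most $\Lambda(\nu)$.}
\end{equation}
Indeed, by the Poincar\'e inequality and the Mecke formula~\cite{LP}, the variance is at most the expected number of points whose deletion shortens the longest chain. Such points belong to every longest chain. Define
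\[
\lo(\nu):=\liminf_{n\to\infty}n^{-\alpha}\Lambda(n\nu),\qquad\up(\nu):=\limsup_{n\to\infty}n^{-\alpha}\Lambda(n\nu).
\]
Both are homogeneous of degree $\alpha$ in $\nu$.

\begin{prop}\label{prop-poisson}
We have $\alpha\le1$, and the following hold.
\begin{enumerate}[(i)]
\item Almost surely, for each disk $D$ there is a random $c>0$ such that, for all small $\ep$, the disk contains at least $c\ep^{-\alpha}$ boxes $Q_1\prec Q_2\prec\cdots$ with disjoint time intervals and $\mu(Q_j)\ge\ep$.
\item Almost surely, $0<\lo(\mu|_D)\le\up(\mu|_D)<\infty$ for each disk $D$.
\item For each $s$, $\sup_{v\ge1}\EE\exp(sv^{-\alpha}\lambda(v))<\infty$. Also, $\EE\lambda(v)\le Cv^\alpha$ for all $v>0$.
\item The variables $n^{-\alpha}L_n(S_0)$, $n\ge1$, and $\ep^\alpha T^*_\ep(S_0)$, $\ep\le1$, are uniformly integrable.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), take $S_0$ with $2S_0\subset D$. By Proposition~\ref{prop-tau}, $\ep^\alpha T^*_\ep(S_0)$ stays between two positive random constants as $\ep\to0$. So for some random integer $A$, we have $128T^*_{A\ep}(S_0)\le T^*_\ep(S_0)/2$ for all small $\ep$. For each integer $A$, apply Lemma~\ref{lem-pack} to the events that all $S$-boxes have mass at least $m(S)/C_A$, with $C_A$ large. Together with Lemma~\ref{lem-box}(ii), this proves (i) after rescaling $\ep$.

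Each box in (i) meets $\Pi_{1/\ep}$ with conditional probability at least $1-e^{-1}$. Hence $\lo(\mu|_D)>0$. Since $\Lambda(\nu)\le\nu(\CC)$, this forces $\alpha\le1$.

The variables $\#(\Pi_{1/m(S)}\cap S)$ are local, and conditionally Poisson with mean at most one. Lemma~\ref{lem-cover} gives $\lambda(v)\le C(\tau(v)+Y)$ for all $v\ge1$, with a single $Y$. Taking conditional expectations given the fields proves the rest of (ii). The same inequality proves (iii) for large $v$. For bounded $v$, use that $\lambda(v)$ is dominated by a Poisson variable of mean $v$.

On the event $2^{j-1}<m(S_0)\vee1\le2^j$, the variables in (iv) are at most $n^{-\alpha}\lambda(2^jn)$ and $\ep^\alpha\tau(2^j/\ep)$. This event has probability $O(2^{-js_0})$. For $1<s<s'<s_0$, H\"older's inequality bounds their $L^s$ norms by $C\sum_{j\ge0}2^{j\alpha}2^{-js_0/s'}<\infty$.
\end{proof}

\section{The longest increasing subsequence has a scaling limit}\label{sec-conv}

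\subsection{A continuum length and the optimal constant}

For a box $R$, define
\[
\ell(R):=\sup\{\lo(f\mu):\ f\in C_c^\infty(\CC),\ 0\le f\le1,\ f=0\text{ on }\Sigma\setminus R\}.
\]
The supremum can be restricted to a fixed countable family of functions, by uniform approximation from below and Proposition~\ref{prop-poisson}(ii). By that proposition and Lemma~\ref{lem-box}(i), we have $0<\ell(R)\le\lo(\mu|_R)<\infty$ for nonempty $R$. The functional $\ell$ is superadditive:
\begin{equation}\label{eqn-superadd}
\ell(R)\ge\sum_j\ell(R_j)\qquad\text{for boxes $R_1\prec\dots\prec R_k$ contained in $R$.}
\end{equation}

\begin{lem}\label{lem-compare}
There is a deterministic $C$, independent of $S_0$, such that a.s.\ every box $R\subset S_0$ satisfies $\limsup_{\ep\to0}\ep^\alpha T^*_\ep(R)\le C\ell(R)$.
\end{lem}

\begin{proof}
Fix $A$ with $A^\alpha\ge512$. Apply Lemma~\ref{lem-pack} to the local events that every $S$-box $Q$ has $\ell(Q)\ge c\,m(S)^\alpha$, with $c$ small. Discard the at most four squares for which $2S$ contains a corner of $R$. Lemma~\ref{lem-box}(ii) and~\eqref{eqn-superadd} give
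\[
\ell(R)\ge c\,\ep^\alpha\big(T^*_\ep(R)-128T^*_{A\ep}(R)-C-Y\big).
\]
The limsup in the statement is finite by Proposition~\ref{prop-tau}, so the lemma follows on sending $\ep\to0$.
\end{proof}

For $c\ge0$ and a bounded set $D$, let
\[
\mcl E_n^c(D):=\sup_{n'\le n}\ \sup_{\text{boxes }R\subset D}\big(cL_{n'}(R)-(n')^\alpha\ell(R)\big)_+ .
\]
Call $c$ \textbf{admissible} if $n^{-\alpha}\mcl E^c_n(D)\to0$ in probability for every $D$. By monotonicity, this convergence persists if $n$ is multiplied by a fixed positive random variable. In particular, it does not depend on the normalization of $h$.

Let $c_*\ge0$ be the supremum of the admissible constants. Then $c_*\le1$, by~\eqref{eqn-var} and the bounds $0<\ell(R)\le\lo(\mu|_R)$. Since $n^{-\alpha}L_n(D)$ is tight, $c_*$ is itself admissible.

A \textbf{rational box} is a box whose intervals have as endpoints the hitting times of prescribed points of $\mathbb Q^2$. Such a box depends only on the curves.

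\begin{lem}\label{lem-rational}
Suppose that $\one_{R\subset S_0}(cn^{-\alpha}L_n(R)-\ell(R))_+\to0$ in probability for each rational box $R$. Then $n^{-\alpha}\mcl E_n^c(S_0)\to0$ in probability.
\end{lem}

\begin{proof}
If $m(S_0)\le M$, a subsquare $S$ of generation $k$ has $L_n(S)\le\lambda_S(nM2^{-bk})$. By Proposition~\ref{prop-poisson}(iii), for $\theta>0$ and large $n$, the probability that some such $S$ has $L_n(S)>\theta n^\alpha$ is at most
\[
\PP[m(S_0)>M]+C4^k\exp(-\theta M^{-\alpha}2^{\alpha bk}).
\]
This is small if we choose first $M$ and then $k$ large.

The hitting times of rational points are dense. So there is a finite family of rational boxes such that, with high probability, each box $R\subset S_0$ contains a possibly empty member $R'$ for which $R\setminus R'$ is covered by four curve segments of diameter less than $2^{-k}|S_0|$. Then $L_n(R)\le L_n(R')+16\theta n^\alpha$ with high probability, and $\ell(R')\le\ell(R)$. This proves the claim with the supremum restricted to $n'=n$.

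Apply this at the intensities $jn/J$, $1\le j\le J$. By monotonicity, the other values of $n'$ add an error of at most $(n/J)^\alpha\,\up(\mu|_{S_0})$. Finally, send $J\to\infty$.
\end{proof}

Next we show that the inequality defining admissibility can be summed over many microscopic boxes.

\begin{lem}\label{lem-patch}
Let $\theta>0$. For each sufficiently large $v$ there is a variable $Y$ with the following property. If $n\ge v/m(S_0)$, and the boxes $R_0\prec\dots\prec R_k$ cover a chain $\Gamma\subset\Pi_n\cap S_0$, then
\[
c_*\#\Gamma\le n^\alpha\sum_{i=0}^k\ell(R_i)+\theta v^\alpha\big(T_{v/n}(\Gamma)+k+1+Y\big).
\]
\end{lem}

\begin{proof}
Given $K$ and $\theta'>0$, call $S$ good if $K_S\le K$ and
\[
c_*L_{n'}(Q)\le(n')^\alpha\ell(Q)+\theta'v^\alpha
\]
for all $n'\le v/m(S)$ and all boxes $Q$ contained in an $S$-box. This event is local. By admissibility, its probability tends to $\PP[K_S\le K]$ as $v\to\infty$. By Proposition~\ref{prop-poisson}(iii) and Cauchy-Schwarz, we can choose $K$, independently of $\theta'$, so that $v^{-\alpha}\|\lambda_S(v)\one_{S\text{ not good}}\|$ is as small as we wish for large $v$.

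Put $\ep=v/n$. Every $\ep$-cell $S$ has $n\le v/m(S)$, so it contains at most $\lambda_S(v)$ points of $\Gamma$. By Lemma~\ref{lem-cover}, the cells which are not good contain at most $\frac\theta2v^\alpha(T_\ep(\Gamma)+Y)$ points of $\Gamma$ in total. Delete these points.

Cut the remaining chain into pieces as follows. Let $z$ be the first point not yet used, let $S$ be its cell, and let $R_i$ contain $z$. The next piece consists of all unused points in $R_i\cap R_{2S}(z)$. They are consecutive, by order-convexity. Unless this piece is the last one in $R_i$, the next point of the chain lies outside $R_{2S}(z)$, and then so do all later points. Hence each pair consisting of a cell $S$ and an $S$-box produces at most one piece which is not last in its $R_i$. By~\eqref{eqn-cells}, there are at most $k+1+CKT_\ep(\Gamma)$ pieces.

Enclose the pieces in boxes $Q_1\prec Q_2\prec\cdots$, each contained in the corresponding $R_i\cap R_{2S}(z)$. Sum the inequality defining goodness over the $Q_j$, use~\eqref{eqn-superadd} in each $R_i$, and take $\theta'=\theta/(2CK)$.
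\end{proof}

\subsection{Core argument}

\begin{prop}\label{prop-core}
For each $f\in C_c^\infty(\CC)$ with $0\le f\le1$,
\begin{equation}\label{eqn-core}
\big(\lo(f\mu)-c_*n^{-\alpha}\Lambda(nf\mu)\big)_+\longrightarrow0\qquad\text{in probability.}
\end{equation}
\end{prop}

If this fails, then at every location there are small regions where the continuum length exceeds $c_*$ times the discrete length by a definite amount, provided the intensity is right. Raising the field in such a region sets the intensity and forces the longest chain to enter, at a bounded cost in probability. It will follow that the longest chain passes through many such regions, so that $c_*$ is not optimal.

\begin{proof}[Proof of Proposition~\ref{prop-core}]
\textit{Step 1: a local event.}
Suppose that for some $p>0$ and all $n$ in an unbounded set $\mcl N$, the variable in~\eqref{eqn-core} is at least $p$ with probability at least $2p$. Take a square $S$ centered at the origin, not necessarily in the grid, which contains the support of $f$. Take it so large that this support lies in one $S$-box with probability at least $1-p/2$. For any square $S'$, let $f_{S'}$ be the copy of $f$ under the translation and dilation taking $S$ to $S'$. Put $\nu_{S'}=f_{S'}\mu/m(S')$.

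For $N\in\mcl N$ and $M\ge1$, let $E_{S'}$ be the event that the support of $f_{S'}$ lies in one $S'$-box, that $\Lambda(x\nu_{S'})\le Mx^\alpha$ for all $x\ge1$, and that some $w\in[N/M,MN]$ satisfies
\begin{equation}\label{eqn-seed}
\Lambda(w\nu_{S'}/2)\ge w^\alpha/M,\qquad w^\alpha\lo(\nu_{S'})\ge c_*\Lambda(w\nu_{S'})+w^\alpha/M .
\end{equation}
This event is local to $S'$. Considering $S'=S$ and $w=Nm(S)$, and using Proposition~\ref{prop-poisson}(ii), we can fix $M$ so that $\PP[E_{S'}]\ge p$ for all large $N\in\mcl N$.

Now fix $S_0$, and normalize $h$ to have average zero on $\partial(3S_0)$. Let $R$ be a rational box, replaced by $\emptyset$ if it is not contained in $S_0$. Let $\Gamma_n$ be a longest chain in $\Pi_n\cap R$, chosen by a fixed measurable rule. For $t\in(0,1]$, put
\[
X_n=n^{-\alpha}L_n(R),\qquad G_t=\{\ell(R)\le(c_*+t)X_n\},\qquad\phi(t)=\limsup_{n\to\infty}\EE[X_n\one_{G_t}].
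\]
We will show that $\phi(t)=0$ for some $t>0$ which does not depend on $S_0$ or $R$.

Fix $0<t<t'\le1$ and $\theta\in(0,1/2)$. Let $N\in\mcl N$ be large, and set
\[
v=N/B,\qquad\ep=v/n,
\]
where the constant $B$ is chosen below. We send $n\to\infty$ with $N$ fixed. The constants $A,B,c_1,C_2,\dots,C_5$ below do not depend on $N,n,S_0,R,t,t',\theta$.

\medskip\noindent\textit{Step 2: the longest chain passes near many of these events.}
Lemma~\ref{lem-cover} applied to $\lambda_S(v)$ gives $\ep^\alpha T_\ep(\Gamma_n)\ge cX_n-o(1)$, where $o(1)$ tends to zero a.s. On $G_t$ we have $\ell(R)\le2X_n$, so Lemma~\ref{lem-compare} gives $\ep^\alpha T_{A\ep}(\Gamma_n)\le CA^{-\alpha}X_n+o(1)$. Fix $A$ such that $128CA^{-\alpha}\le c/2$.

We define a local event $H_S$, with $\PP[H_S]\ge1-p_A$, by the following three conditions.
\begin{enumerate}[(a)]
\item Each $S$-box contains a square $S'$ of side $2^{-k_0}|S|$ such that $E_{S'}$ occurs and $m(S')\ge m(S)/C_2$.
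\item The sum of $\lambda_{S''}(Av)$ over the squares $S''$ of side $|S|/2$ meeting $2S$ is at most $C_2v^\alpha$.
\item For each $S'\subset3S$ of side $2^{-k_0}|S|$ and each $K$ in a finite set $\mcl K$, the function $g=\gamma^{-1}\log(1+Kf_{S'})$ satisfies $|(h,g)_\nabla|\le C_3$, where $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product.
\end{enumerate}
The constants are chosen in the following order. First choose $k_0$ and $C_2$ by Lemma~\ref{lem-abundance} and Proposition~\ref{prop-poisson}(iii). Next choose $B$ so that
\begin{equation}\label{eqn-B}
(B/M)^\alpha/(2M)\ge C_2+1 .
\end{equation}
Then choose $\mcl K\subset(0,\infty)$ to meet $[(1-\frac1{4M^2})y,y]$ for every $y\in[B/(MA),BMC_2]$. Finally, choose $C_3$ large. This is possible because the number of functions $g$ and their energies are bounded independently of $S$.

Call $S$ a \textbf{candidate} if it is $(\ep,A)$-tame, it meets $\Gamma_n$, the event $H_S$ occurs, and $2S$ contains no corner of $R$. By Lemma~\ref{lem-pack}, the number $\mcl C_n$ of candidates satisfies
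\begin{equation}\label{eqn-candidates}
\ep^\alpha\mcl C_n\ge c_1X_n-o(1)\qquad\text{on }G_t .
\end{equation}
For a candidate, the squares in (b) have $m(S'')\le m(S)\le Av/n$. Thus $L_n(2S)\le C_2v^\alpha$.

\medskip\noindent\textit{Step 3: raising the field.}
Let $A'=A(1+\max\mcl K)$. Call $S$ a \textbf{gain square} if it is $(\ep,A')$-tame and there is an $S$-box $Q\subset R$ which meets $\Gamma_n$ and satisfies
\begin{equation}\label{eqn-gain}
n^\alpha\ell(Q)\ge c_*L_n(2S)+v^\alpha .
\end{equation}
Let $\mcl G_n$ be the number of gain squares. We claim that, for large $n$,
\begin{equation}\label{eqn-count}
\EE\big[\mcl C_n\one_{G_t}\one_{X_n\ge n^{-\alpha/2}}\big]\le C_4\,\EE[\mcl G_n\one_{G_{t'}}].
\end{equation}

For a deterministic triple $(S,S',K)$ as in (c), modify the configuration as follows. Replace $h$ by $h+g$, which replaces $\mu$ by $\mu+Kf_{S'}\mu$. Add to $\Pi$ a conditionally independent Poisson process of intensity $Kf_{S'}\mu\otimes dt$. The curves are unchanged. We put a tilde on quantities computed after the modification. By the Cameron-Martin theorem, the law of the new configuration has density $\exp((h,g)_\nabla-\frac12(g,g)_\nabla)$ with respect to the original law.

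Suppose that $G_t$ occurs, that $X_n\ge n^{-\alpha/2}$, and that $S$ is a candidate. Take $z\in\Gamma_n\cap S$ and let $Q=R_{2S}(z)\subset R$. Take $S'$ in $Q$ as in (a), and $w$ as in~\eqref{eqn-seed}. Since $nm(S')\in[v/C_2,Av]$, there is $K\in\mcl K$ with
\[
w':=nKm(S')\in\big[(1-\tfrac1{4M^2})w,\ w\big].
\]
Consider the modification for this triple. The added points with mark at most $n$ have intensity $w'\nu_{S'}$ and lie in $Q$. Let $L^+$ be the size of their longest chain. Its conditional mean $\Lambda(w'\nu_{S'})$ lies in $[w^\alpha/M,Mw^\alpha]$. By~\eqref{eqn-var}, for large $N$ it is within $w^\alpha/(4M)$ of this mean with conditional probability at least $1/2$. On this event, \eqref{eqn-seed}, \eqref{eqn-B}, and $\lo(\nu_{S'})\le M$ give
\begin{equation}\label{eqn-added}
L^+>C_2v^\alpha,\qquad
n^\alpha\lo(Kf_{S'}\mu)=(w')^\alpha\lo(\nu_{S'})\ge c_*L^++\frac{w^\alpha}{2M}\ge c_*L^++(C_2+1)v^\alpha .
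\end{equation}
We check that, after the modification, $S$ is a gain square and $G_{t'}$ occurs.
\begin{itemize}
\item Masses are multiplied by factors in $[1,1+K]$, so $S$ is $(\ep,A')$-tame.
\item By Lemma~\ref{lem-box}(ii), we may replace $\Gamma_n\cap2S$ by the added chain. This gives a strictly longer chain in $R$. So every new longest chain uses an added point, and therefore meets $Q$.
\item The test function $Kf_{S'}/(1+Kf_{S'})$ shows that $\wt\ell(Q)\ge\lo(Kf_{S'}\mu)$. Also $\wt L_n(2S)\le C_2v^\alpha+L^+$. Since $c_*\le1$, \eqref{eqn-added} implies~\eqref{eqn-gain}.
\item We have $\wt X_n\ge X_n\ge n^{-\alpha/2}$. Subadditivity of $\Lambda$ gives
\[
\wt\ell(R)\le\ell(R)+\up(Kf_{S'}\mu)\le\ell(R)+M(MN/n)^\alpha .
\]
Hence $G_{t'}$ occurs once $n$ exceeds a deterministic threshold.
\end{itemize}
By (c), the Cameron-Martin density is bounded by a constant at the modified configuration. For each $S$ there are boundedly many pairs $(S',K)$. A union bound over these pairs gives
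\[
\PP[G_t,\ X_n\ge n^{-\alpha/2},\ S\text{ is a candidate}]\le C_4\,\PP[G_{t'},\ S\text{ is a gain square}].
\]
Summing over $S$ proves~\eqref{eqn-count}.

\medskip\noindent\textit{Step 4: there are few gain squares on $G_{t'}$.}
Suppose that $\mcl G_n\ge1$, so that $\ep\le m(S_0)$. By~\eqref{eqn-tame}, we can select $k\ge\mcl G_n/M_{A'}$ separated gain squares $S_1,\dots,S_k$, with boxes $Q_1\prec\dots\prec Q_k$. Almost surely, no Poisson point lies on any circle $\partial(2S)$. So the gaps between the time intervals of the $Q_j$ define boxes $R_i\subset R$ which cover $\Gamma_n\setminus\bigcup_j2S_j$ and are interlaced as
\[
R_0\prec Q_1\prec R_1\prec\dots\prec Q_k\prec R_k .
\]
Take $N$ so large that Lemma~\ref{lem-patch} applies. Combining that lemma with~\eqref{eqn-superadd} and~\eqref{eqn-gain} gives
\[
n^\alpha\ell(R)\ge c_*L_n(R)+kv^\alpha-\theta v^\alpha\big(T_\ep^*(S_0)+k+1+Y\big).
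\]
On $G_{t'}$ the left side is at most $(c_*+t')L_n(R)$. Therefore
\begin{equation}\label{eqn-few}
\ep^\alpha\mcl G_n\le C_5\Big(t'X_n+\theta\ep^\alpha\big(T^*_\ep(S_0)+1+Y\big)\Big)\qquad\text{on }G_{t'} .
\end{equation}

\medskip\noindent\textit{Step 5: conclusion.}
Combine~\eqref{eqn-candidates}, \eqref{eqn-count}, and~\eqref{eqn-few}, and send $n\to\infty$ using Proposition~\ref{prop-poisson}(iv). We obtain
\[
c_1\phi(t)\le C_4C_5\big(t'\phi(t')+C(S_0)\theta\big).
\]
This inequality no longer involves $N$, so we can send $\theta\to0$. Let $t_0=\min\{1,c_1/(2C_4C_5)\}$. Then $\phi(t)\le\phi(t')/2$ whenever $t<t'\le t_0$. Since $\phi$ is bounded, iteration gives $\phi(t)=0$ for $t=t_0/2$.

For this $t$, we have $((c_*+t)X_n-\ell(R))_+\le2X_n\one_{G_t}\to0$ in $L^1$. As $t$ does not depend on $R$ or $S_0$, Lemma~\ref{lem-rational} shows that $c_*+t$ is admissible. This is a contradiction.
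\end{proof}

Taking $f\ne0$ in Proposition~\ref{prop-core} shows that $c_*>0$. Moreover, for every box $R$ determined by the curves,
\begin{equation}\label{eqn-box-limit}
n^{-\alpha}\Lambda(n\mu|_R)\longrightarrow\ell(R)/c_*\qquad\text{in probability.}
\end{equation}
The upper bound follows from admissibility and~\eqref{eqn-var}. The lower bound follows from Proposition~\ref{prop-core}, applied to the countable family of functions which defines $\ell$.

\subsection{Transfer to the quantum sphere}\label{sec-sphere}

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
By~\cite[Definition 2.2]{BGS}, the law of $\sph$ is absolutely continuous with respect to the law of $F\mu$ divided by its total mass, where
\[
F(z)=|z|^{-\gamma^2}|z-1|^{-\gamma^2}\max\{|z|,1\}^{2\gamma^2-4}.
\]
Let $U_\delta=\{|z|<\delta\}\cup\{|z-1|<\delta\}\cup\{|z|>1/\delta\}$. We first show that, for each $\theta>0$,
\begin{equation}\label{eqn-sing}
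\lim_{\delta\to0}\sup_n\PP\big[\Lambda(nF\mu|_{U_\delta})>\theta n^\alpha\big]=0 .
\end{equation}
Cover the dyadic annuli of radius $2^{-k}$ around $0$ and $1$, and of radius $2^k$ around $0$, by boundedly many squares each. Choose the squares with sides comparable to the radius, and so that $F$ varies by a bounded factor on each. Let $F_S=\sup_SF$.

By LQG scaling, $m(S)=|S|^{2+\gamma^2/2}e^{\gamma h_S}m_S$, where $h_S$ is the average of $h$ on $\partial(20S)$, and $m_S$ has a fixed law with finite mean. The variance of $h_S$ is $O(k)$. In all three cases,
\[
F_S|S|^{2+\gamma^2/2}\le C2^{-(2-\gamma^2/2)k}.
\]
By the Borel-Cantelli lemma, for some $c>0$, the event that $F_Sm(S)\le M2^{-ck}$ for all of these squares has probability tending to one as $M\to\infty$. On this event, $\Lambda(nF\mu|_S)\le\EE[\lambda_S(nM2^{-ck})\mid h,\wh h]$. The right side has mean at most $C(nM2^{-ck})^\alpha$, by Proposition~\ref{prop-poisson}(iii). Summing over the squares which meet $U_\delta$ and using Markov's inequality proves~\eqref{eqn-sing}.

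Let $F_\delta\le F$ be a positive locally Lipschitz function on $\CC$ which equals $F$ outside $U_\delta$. Let $R$ be a box, determined by the curves, which contains $\{|z|\le1/\delta\}$. On any fixed disk, the law of $F_\delta\mu$ is absolutely continuous with respect to that of a constant multiple of $\mu$, by the Cameron-Martin theorem. Since $R$ is bounded, \eqref{eqn-box-limit} shows that $n^{-\alpha}\Lambda(nF_\delta\mu|_R)$ converges in probability. Moreover,
\[
0\le\Lambda(nF\mu)-\Lambda(nF_\delta\mu|_R)\le\Lambda(nF\mu|_{U_\delta}).
\]
So $n^{-\alpha}\Lambda(nF\mu)$ is Cauchy in probability. Its limit is finite, and is positive by Proposition~\ref{prop-poisson}(ii). By monotonicity in $n$, convergence persists when we divide the measure by its total mass. Therefore
\begin{equation}\label{eqn-sphere-limit}
n^{-\alpha}\Lambda(n\sph)\longrightarrow\mcl X\in(0,\infty)\qquad\text{in probability.}
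\end{equation}
The left side is a function of $\perm$, so $\mcl X$ is as well.

Finally, $\LIS(\sigma_n)$ is the size of the longest chain among $n$ samples from $\sph$. With probability tending to one, these samples can be sandwiched between Poisson processes of intensities $(1\pm\delta)n\sph$. Thus~\eqref{eqn-var} and~\eqref{eqn-sphere-limit} give $n^{-\alpha}\LIS(\sigma_n)\to\mcl X$. Since $\mcl X>0$, the sublinearity theorem~\cite[Theorem 1.13]{BGS} forces $\alpha<1$. Reversing $\eta_2$ gives the statement for $\LDS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rate}]
Let $N(\delta)$ be the largest number of rectangles in $[0,1]^2$, each of $\perm$-mass at least $\delta$, such that each lies above and to the right of the preceding one. We have $(1-e^{-1})N(\delta)\le\Lambda(\sph/\delta)$, so $\delta^\alpha N(\delta)$ is tight by~\eqref{eqn-sphere-limit}. By Proposition~\ref{prop-poisson}(i) and the description of $\sph$ above, a.s.\ $\liminf_{\delta\to0}\delta^\alpha N(\delta)>0$.

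Let $\sigma$ be as in the definition of $\Phi(\delta)$. Cut a longest increasing subsequence into consecutive blocks of size $\lceil2\delta|\sigma|\rceil\le3\delta|\sigma|$. The small squares of each full block span a rectangle of $\perm_\sigma$-mass at least $2\delta$, and hence of $\perm$-mass at least $\delta$. Thus $\Phi(\delta)\le3\delta(N(\delta)+1)$.

Conversely, take $N(\delta)$ rectangles as above and shrink them to have mass exactly $\delta$. Within each one, replace $\perm$ by the increasing coupling of its two marginals. This gives a permuton $\perm'$ with mass at least $\delta N(\delta)$ on an increasing set. Each horizontal or vertical line cuts at most one of the rectangles, so $d_\square(\perm,\perm')\le4\delta$. A large permutation sampled from $\perm'$ shows that $\Phi(5\delta)\ge\delta N(\delta)/2$.
\end{proof}

\section{The exponent is larger than one half}\label{sec-half}

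Both proofs in this section use the positivity and finiteness of $\lo$ at the exact exponent.

\subsection{The Erd\H os-Szekeres bound is not attained}

\begin{prop}\label{prop-es}
We have $\alpha+\alpha'>1$.
\end{prop}

\begin{proof}
Suppose that $\alpha+\alpha'=1$. Let $\lo'$ be the analog of $\lo$ for decreasing subsequences, and put $P(\nu)=\lo(\nu)\lo'(\nu)$. This functional is homogeneous of degree one.

\medskip\noindent\textit{Step 1: a weighted Erd\H os-Szekeres inequality.}
Let $D_j$ be disjoint disks in a disk $D$, and let $Q_j=R_{D_j}(z_j)$. We claim that
\begin{equation}\label{eqn-es}
P(\mu|_D)\ge\sum_jP(\mu|_{Q_j}).
\end{equation}
This is the usual weighted form of Seidenberg's argument~\cite{Sei}. We may assume that there are finitely many disks. Any two of the boxes are in increasing or decreasing position. Put $a_j=\lo(\mu|_{Q_j})$ and $b_j=\lo'(\mu|_{Q_j})$. Let $x_j$ be the largest $a$-weight of an increasing sequence of the boxes ending at $Q_j$. Define $y_j$ similarly, with $b$-weights and decreasing sequences. The rectangles $(x_j-a_j,x_j)\times(y_j-b_j,y_j)$ are disjoint. By superadditivity, they lie in $[0,\lo(\mu|_D)]\times[0,\lo'(\mu|_D)]$. Comparing areas proves~\eqref{eqn-es}.

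\medskip\noindent\textit{Step 2: large ratios occur.}
Fix $K>0$. Let $\wt\mu=|z|^{-\gamma^2}\mu$ and $B_r=\{|z|<r\}$. Let $E_r$ be the event that some box $Q=R_{B_r}(z)$ satisfies $P(\wt\mu|_Q)\ge K\wt\mu(\overline{B_r})$. By homogeneity and scaling, $\PP[E_r]$ does not depend on $r$. We show that it is positive.

Let $f_S\ge0$ be scaled copies of a nonzero smooth function supported in the interior of a square. For a small constant $c$, with probability at least $1/2$ some $S$-box $Q'$ satisfies
\[
\lo(f_S\mu|_{Q'})\ge c\,\mu(f_S)^\alpha\qquad\text{and}\qquad\lo'(f_S\mu|_{Q'})\ge c\,\mu(f_S)^{\alpha'},
\]
where $\mu(f)=\int f\,d\mu$. This event is local. By Lemma~\ref{lem-dec}, a.s.\ every disk contains a square for which it occurs. By Lemma~\ref{lem-box}, a box $Q=R_{B_1}(z)$ therefore contains $J$ such squares in increasing position and $J$ in decreasing position, all away from $0$.

Put $x=\wt\mu(\overline{B_1})$. For each of these $2J$ squares, add to $\wt\mu$ a rational multiple of $f_S\mu$ with mass in $[x,2x]$. The new measure gives $\overline{B_1}$ mass at most $5Jx$, and its restriction to $Q$ has $P\ge c^2J^2x$. Thus, for $J\ge5K/c^2$, a.s.\ one of countably many Cameron-Martin shifts of $h$ brings the configuration into $E_1$. Hence $\PP[E_1]>0$.

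\medskip\noindent\textit{Step 3: covering.}
The event that $E_{2^{-k}}$ occurs infinitely often has positive probability, and is determined by the fields in any neighborhood of $0$. The germ $\sigma$-algebra at a point of finitely many independent GFFs is trivial: by local absolute continuity it suffices to consider zero-boundary fields, and functions vanishing near the point are dense in their Dirichlet space. So this event has probability one.

Near a $\mu$-typical point $z$, the law of the field modulo constants is absolutely continuous with respect to that of $h-\gamma\log|\cdot-z|$~\cite[Section 3.3]{DS}. The curves are independent of $h$ and translation invariant. Consequently, a.s.\ $\mu$-almost every point is the center of arbitrarily small disks $D'$ having a box $Q=R_{D'}(z')$ with $P(\mu|_Q)\ge K\mu(\overline{D'})$.

By the Vitali covering theorem for Radon measures~\cite[Theorem 2.8]{Mat}, there are disjoint such disks in $B_1$ whose closures cover $\mu$-almost all of $B_1$. Then~\eqref{eqn-es} gives $P(\mu|_{B_1})\ge K\mu(B_1)$. Since $K$ is arbitrary, this contradicts Proposition~\ref{prop-poisson}(ii).
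\end{proof}

\subsection{Skew Brownian permutons}

We recall the construction from~\cite{Bor}. Let $(W^1,W^2)$ be a planar Brownian motion with correlation $\rho$. For each $s\ge0$, the equation
\[
dZ^{(s)}_t=\one_{Z^{(s)}_t>0}\,dW^2_t-\one_{Z^{(s)}_t\le0}\,dW^1_t+(2q-1)\,d\mcl L_t,\qquad t\ge s,\qquad Z^{(s)}_s=0,
\]
has a pathwise unique strong solution. Here $\mcl L$ is the symmetric local time of $Z^{(s)}$ at zero. The solution is a skew Brownian motion with parameter $q$. Solutions coalesce when they meet, so they do not cross. Write $s\prec t$ if $s<t$ and $Z_t^{(s)}<0$.

The skew Brownian permuton is obtained by driving the same equations with a Brownian excursion in the quadrant. Two samples from it, with first coordinates $s<t$, a.s.\ form an increasing pair if and only if $s\prec t$.

\begin{prop}\label{prop-skew}
For each skew Brownian permuton with $(\rho,q)\in(-1,1)\times(0,1)$, we have $\alpha,\alpha'>1/2$.
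\end{prop}

\begin{proof}
We work with the unconditioned Brownian motion. For a bounded Borel set $I$ of times, define $\lo(I)$ as before, using Lebesgue measure on $I$ and the relation $\prec$.

The increments of the excursion on $[1/4,3/4]$ have a law equivalent to that of Brownian increments. Indeed, on this interval the excursion is a Brownian motion restricted to stay in the quadrant, weighted by a strictly positive function of its two endpoints. For the excursion, $\lo([1/4,3/4])$ is finite by~\eqref{eqn-sphere-limit}. It is positive by Proposition~\ref{prop-poisson}(ii), since the corresponding segment of $\eta_1$ contains a disk. By stationarity and scaling, for the unconditioned motion,
\begin{equation}\label{eqn-bm}
\lo([s,s+T])\overset d=T^\alpha\lo([0,1]),\qquad 0<\lo([0,1])<\infty\quad\text{a.s.}
\end{equation}

Let $\zeta_a$ be the hitting time of $-a$ by $W^2$. For $0\le a<a'$, put
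\[
I(a,a')=\{t\in(\zeta_a,\zeta_{a'}):Z^{(\zeta_a)}_t<0\},\qquad\xi=\lo(I(0,1))<\infty .
\]
A solution started before $\zeta_a$ is nonpositive at time $\zeta_a$. Otherwise its value would equal the increment of $W^2$ since its last zero, and this increment is negative. By non-crossing, it stays at or below $Z^{(\zeta_a)}$ afterwards.

It follows that, up to null sets, the sets $I(\frac{j-1}k,\frac jk)$, $1\le j\le k$, are contained in $I(0,1)$ and are ordered by $\prec$. By superadditivity, the strong Markov property, and scaling,
\[
\xi\ge k^{-2\alpha}\sum_{j=1}^k\xi_{k,j},
\]
where $\xi_{k,1},\dots,\xi_{k,k}$ are independent copies of $\xi$. If $\alpha\le1/2$, the weak law of large numbers gives $\xi\ge\EE\xi$ a.s. Then $\xi$ is a.s.\ equal to a finite constant.

On the other hand, $\xi$ is unbounded. Given $T$, choose $K$ so that with probability at least $3/4$ neither coordinate of $W$ moves by $K$ within time $T$. For small $\delta$, the event $\{Z^{(0)}_\delta<0,\ \zeta_1>\delta\}$ has positive probability, since $q<1$. Forcing both coordinates of $W$ to rise after time $\delta$, we see that with positive probability
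\[
\zeta_1>1,\qquad Z_1^{(0)}<-K,\qquad W_1^2>K .
\]
Given this event, $[1,1+T]\subset I(0,1)$ with probability at least $3/4$. By~\eqref{eqn-bm}, we also have $\lo([1,1+T])\ge cT^\alpha$ with conditional probability at least $3/4$, where $c$ does not depend on $T$. So $\PP[\xi\ge cT^\alpha]>0$ for every $T$, and hence $\alpha>1/2$.

The same proof with $(W^1,W^2,Z,q)$ replaced by $(W^2,W^1,-Z,1-q)$ gives $\alpha'>1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-half}]
In case (I), reversing $\eta_2$ preserves the joint law of the curves~\cite[Section 2.4]{BGS}, so $\alpha=\alpha'$. The theorem now follows from Propositions~\ref{prop-es} and~\ref{prop-skew}.
\end{proof}

\section{Open problems}

\begin{prob}
Compute $\alpha$ for the meandric permuton and for a general skew Brownian permuton. Simulations of uniform meanders in~\cite{BGS} suggest a value near $0.69$ in the first case.
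\end{prob}

\begin{prob}
Does the conclusion of Theorem~\ref{thm-limit} hold, in law and up to a deterministic factor, for uniform Baxter, strong-Baxter, and semi-Baxter permutations? Are the subsequential limits in~\cite{BGSP} constant multiples of the length functional $\ell$ of Section~\ref{sec-conv}?
\end{prob}

\end{document}
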